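\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\adj}{adj}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\gl}{\mathrm{gl}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\PP}{\mathbb P}
\newcommand{\Aff}{\mathbb A}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
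\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\hT}{\widehat T}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title{Rational curves on Fano varieties over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth Fano variety of Picard rank one whose Kontsevich spaces are irreducible, and generically parametrise free curves, in characteristic zero. For almost all reductions of $X$ to a large finite field, we obtain an asymptotic formula for the number of sufficiently free rational curves through any prescribed points, the field being fixed and the degree tending to infinity. Apart from the value of the leading constant, this is Manin's conjecture for free curves. It is deduced from a homological stability theorem with a linear range.
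\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a smooth Fano variety of dimension $n$ over a finite field $\Fq$, with $-K_X=rH$ for an ample line bundle $H$. A \emph{rational curve of degree $e$} on $X$ is a morphism $f:\PP^1\to X$ with $\deg f^*H=e$. These morphisms form a scheme $\Mor_e$ of expected dimension $re+n$, whose $\Fq$-points are the $\Fq(t)$-points of $X$ of anticanonical height $q^{re}$. Batyrev's heuristic for Manin's conjecture (see \cite{LT}) says that $\Mor_e$ should be irreducible, and should therefore have about $q^{re+n}$ points. The Lang--Weil estimate justifies the second step when $q$ is large in terms of $e$. Manin's conjecture, however, keeps $q$ fixed and lets $e$ grow. Our aim is to justify the step in this regime.

Let $R\subset\CC$ be a finitely generated ring, such as a ring of $S$-integers in a number field. Let $\cX$ be a smooth projective $R$-scheme of relative dimension $n\geq2$, with an ample line bundle $H$ such that $\Pic\cX_\CC=\mathbb ZH$ and $-K_{\cX/R}=rH$, where $r\geq1$. We make the following assumption on the complex fibre.
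\begin{itemize}
\item[$(*)$] For each $e\geq1$, the Kontsevich space $\Mbar_{0,0}(\cX_\CC,e)$ is either empty, or is irreducible and contains a free curve. It is non-empty for all large $e$.
\end{itemize}

Accumulating subvarieties have to be discounted, and we do so by a freeness condition, following Peyre \cite{Pey17} and Browning--Sawin \cite{BS}. Fix $\varepsilon>0$, and call a curve $f$ of degree $e$ \emph{sufficiently free} if every summand of $f^*T_X$ has degree at least $\varepsilon e$. Let $Z$ be a finite, possibly empty, set of closed points of $\PP^1_{\Fq}$, and let $y=(y_v)\in\prod_{v\in Z}X(\mathbb F_v)$. Denote by $N_y(e)$ the number of sufficiently free $f\in\Mor_e(\Fq)$ with $f(v)=y_v$ for all $v\in Z$.

\begin{theorem}\label{main}
Assume $(*)$ and let $\varepsilon>0$ be small enough. There are a non-zero $\rho\in R$ and constants $q_0,\eta>0$ with the following property. Let $X$ be the reduction of $\cX$ along a homomorphism $R[1/\rho]\to\Fq$, where $q\geq q_0$. Then there is a positive constant $c_X=1+O(q^{-1/2})$ such that
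$$
N_y(e)=\frac{c_X\,q^{re+n}}{\prod_{v\in Z}\#X(\mathbb F_v)}\left(1+O(q^{-\eta e})\right)
$$
for all $Z$, $y$ and $e$ with $\max\{1,\deg Z\}\leq\eta e$. The implied constants depend only on $\cX$ and $\varepsilon$.
\end{theorem}

When $Z$ is empty, this is the asymptotic formula predicted by Manin's conjecture, with a power saving. We do not prove that $c_X$ is Peyre's constant. Over a number field, the theorem applies at all but finitely many primes.

M\^anz\u a\c teanu \cite{Man} counts curves through two points of a cubic hypersurface in at least ten variables, and deduces that their moduli space is irreducible. Theorem \ref{main} reverses this implication. Earlier formulae with $q$ fixed depend on special features of $X$. A group action is used for toric and flag varieties \cite{Bou,Pey12}, and a blow-up description for quartic del Pezzo surfaces \cite{DLTT}. The circle method treats complete intersections of low degree \cite{Lee,BV,BS,Bur}; Sawin's geometric form of it \cite{Saw} led Hase-Liu \cite{HL} to a range that is quadratic in the degree. Our argument needs no description of $X$, and $(*)$ is known in many cases.

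\begin{corollary}\label{examples}
The conclusion of Theorem \ref{main} holds if $\cX_\CC$ has Picard rank one and is
\begin{enumerate}
\item a very general hypersurface of degree at most $n-1$ in $\PP^{n+1}$;
\item a Fano variety with $r=n-1$ and $n\geq4$; or
\item a Fano variety with $r=n-2$ and $n\geq5$, assumed to be general in moduli if $H^n\leq4$.
\end{enumerate}
\end{corollary}

These varieties are covered by lines, so they contain free curves of every degree. Their Kontsevich spaces are irreducible by Riedl--Yang \cite{RY}, Okamura \cite[Theorem 1.2]{Oka} and Jovinelly--Okamura \cite[Theorems 1.1 and 1.7]{JO}, respectively. Case (3) includes every Gushel--Mukai variety of dimension five or six. For hypersurfaces in Grassmannians, see Findley \cite{Fin}. On the other hand, $(*)$ fails for varieties such as cubic threefolds, on which multiple covers of lines form extra components.

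Koll\'ar and Szab\'o \cite{KS} find a rational curve through given points of a separably rationally connected variety over $\Fq$, provided that $q$ is large in terms of the number of points. For cubic hypersurfaces, Koll\'ar \cite{Kol08} removes this dependence by using third points of intersection. Theorem \ref{main} removes it under $(*)$, with a linear bound for the degree.

\begin{corollary}\label{interp}
Let $X$ be as in Theorem \ref{main}. For every non-empty $Z$, every $y$ and every $e\geq\eta^{-1}\deg Z$, there is a rational curve $f$ of degree $e$ over $\Fq$ with $f(v)=y_v$ for all $v\in Z$. In particular, $X(\Fq(t))$ is Zariski dense in $X_{\Fq(t)}$.
\end{corollary}

The first assertion follows on enlarging $q_0$. For the second, spread out a non-empty open subset over an open part of $\PP^1$ and choose $y_v$ in it.

Theorem \ref{main} comes from the following geometric statement.

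\begin{theorem}\label{stab}
Let $\cX,\varepsilon,\rho,\eta$ be as in Theorem \ref{main}, and let $k$ be an algebraically closed field over $R[1/\rho]$. Fix $s\geq1$ distinct points $p_i\in\PP^1(k)$. Let $M$ be the variety of sufficiently free curves of degree $e$ on $\cX_k$ with $f(p_i)=y_i$ for all $i$. Then, in the range $j+s\leq\eta e$, the dimension of $H^j(M,\QQ_\ell)$ is independent of $e$ and of the points $y_i\in\cX(k)$.
\end{theorem}

Stability of this kind was conjectured by Cohen, Jones and Segal \cite{CJS}. Over $\CC$, Beraldo \cite{Ber} has recently identified the limit of the spaces of based rational curves under gluing with the double loop space, for every rationally connected variety. His method is analytic and gives no stable range. To count points with $q$ fixed, we need a linear range in positive characteristic.

The proof is a form of bend-and-break with parameters. Write a curve as a tuple of polynomials. Having a base point of given order at $t=0$ is then a linear condition of bounded codimension. A Lefschetz theorem, in the spirit of Goresky--MacPherson \cite{GM}, therefore pushes homology classes of low degree towards curves with a bubble at $0$. We analyse the boundary with Drinfeld's finite-dimensional models for arc spaces \cite{Dri}, whose use for global spaces of maps goes back to Bouthier--Ng\^o--Sakellaridis \cite{BNS}. This shows that any failure of stability is inherited from a smaller degree by attaching a bubble. Sliding the bubble to the marked point, a device also found in \cite{Ber}, shows that this operation is nilpotent. The passage from stability to point counting follows Ellenberg--Venkatesh--Westerland \cite{EVW}, with Katz's bound for Betti numbers used as in \cite{Saw}.

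\section{Preliminaries}\label{prelim}

Until Section \ref{mainterm}, $k$ is an algebraically closed field over $R$ and $X=\cX_k$. We invert a prime $\ell$ in $R$. All constants depend only on $\cX$ and $\varepsilon$. Fix $h\geq2$ such that $hH$ embeds $\cX$ as a proper closed subscheme of $\PP^N_R$. Fix equations for $\cX$ of a common degree $d_0\geq2$, and put $d_1=(N-n)(d_0-1)$. The kernel $\hT\subset\mathcal O_X(1)^{N+1}$ of their Jacobian matrix is an extension of $T_X$ by $\mathcal O_X$.

A map $f:\PP^1\to X$ is \emph{$m$-free} if $H^1(f^*T_X(-m))=0$. Restriction to a divisor of degree at most $m$ is then smooth at $f$. \emph{Free} means $1$-free, so that constant maps are free, and \emph{very free} means $2$-free. Let $T_a\subset\Mor_a$ be the very free locus, regarded as a smooth $X$-scheme by evaluation at $\infty$.

\begin{lemma}\label{bounded}
Let $k=\CC$.
\begin{enumerate}
\item If $a\geq1$ and $\Mbar_{0,0}(X,a)\neq\emptyset$, then $ra\geq2$, and $\Mor_a$ and $\Mbar_{0,2}(X,a)$ are irreducible of dimensions $ra+n$ and $ra+n-1$. Each evaluation map on $\Mbar_{0,2}(X,a)$ is surjective.
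\item The points joined to any given point by a genus zero stable map of degree $a$ form a set of dimension at most $ra$.
\item There are $a_0\geq1$ and $c_1>0$ such that, for $a\geq a_0$, the map $T_a\to X$ is surjective with geometrically irreducible generic fibre, and $H^1(f^*\hT(-\lfloor c_1a\rfloor))=0$ for generic $f\in\Mor_a$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from $(*)$. For (2), let $F$ be a fibre of $\Mbar_{0,1}(X,a)\to X$. Attaching $j$ members of $F$ to a contracted component gives a subvariety of $\Mbar_{0,0}(X,ja)$ of dimension $j\dim F+j-3$. This is at most $jra+n-3$, so $\dim F\leq ra-1$ on taking $j>n$.

For some $a_1$, there is a very free curve of degree $a_1$ through every point of $X$ \cite[IV.3.9, V.2.13]{Kol96}. Deform it, keeping that point, until it meets a free curve of degree $a-a_1$, and smooth the union. This gives the surjectivity in (3). If $f$ is very free, the extension $f^*\hT$ is non-split, because its class maps to $c_1(f^*\mathcal O(1))\neq0$ in $H^1(\Omega_{\PP^1})$. Hence $f^*\hT$ is ample. The vanishing in (3) follows on taking a cover of $f$, attaching a free curve of bounded degree, and smoothing.

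Finally, let $\Pi_a$ be the set of components of the space of free maps of degree $a$ sending $\infty$ to a geometric generic point of $X$. By (1), the Galois group of the function field of $X$ acts transitively on $\Pi_a$. Attaching curves to a contracted component and smoothing makes $\coprod\Pi_a$ a commutative semigroup, compatibly with this action. The sum of all elements of $\Pi_{a_1}$ is invariant. If its degree is $a_2$, then $\Pi_{ja_2}$ is a point for each $j\geq1$. For $\tau,\tau'\in\Pi_a$ we obtain $a_2\tau=\tau'+(a_2-1)\tau$, and so $\tau+a_2\tau=\tau'+a_2\tau$. Thus $\tau+a_2\tau$ is invariant. Letting $a$ run through the residues modulo $a_2$, we see that $\Pi_a$ is a point for all large $a$.
\end{proof}

We shall use Lemma \ref{bounded} in only finitely many degrees. After inverting an element $\rho\in R$, it holds in those degrees for every $k$. In the same degrees we may assume that non-constant maps $\PP^1\to X$ are separable, that non-free maps do not dominate $X$, and that maps which are not very free do not dominate $X\times X$ under evaluation at two points. Moreover, $X$ is simply connected, being a specialisation of a complex Fano variety.

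All sheaves are $\ell$-adic. For a locally closed subset $M$, we write $\QQ_M$ for its constant sheaf extended by zero. If $\pi:Y\to B$ is smooth of relative dimension $d$, put
$$
\cH_j(Y/B)=R^{2d-j}\pi_!\QQ_\ell(d).
$$
This sheaf is covariant in $Y$ and commutes with base change. When $B$ is a geometric point, we denote it by $H_j(Y)$; it is then dual to $H^j(Y,\QQ_\ell)$.

Say that a complex $G$ has \emph{level at most $\lambda$} if $j+2\dim\supp H^j(G)\leq\lambda$ for all $j$. This property is preserved by $R\pi_!$ for any morphism $\pi$. In particular, it implies that $H_c^j(G)=0$ for $j>\lambda$.

\begin{lemma}\label{artin}
Let $M\subset Y$ be locally closed of dimension $d$. Let $\iota:\Lambda\to Y$ be a closed subset whose complement is, locally on $Y$, a union of $\kappa$ affine open sets. Then
$$
j+\dim\supp H^j(\iota^!\QQ_M)\leq d+\kappa\qquad\text{for all }j.
$$
If $Y$ is a projective space and $\Lambda$ is linear of codimension $\kappa$, then $H^j(\Lambda,\iota^!\QQ_M)\to H^j_c(M)$ is an isomorphism for $j>d+\kappa$.
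\end{lemma}

\begin{proof}
The sheaf $\QQ_M$ lies in perverse degrees at most $d$. Both claims follow from Artin's vanishing theorem \cite[4.1.1]{BBD}, applied to the \v Cech complex of the affine cover of $Y\setminus\Lambda$.
\end{proof}

A scheme or complex over $\Aff^1$ will be called \emph{isotrivial} if its restriction over $\Gm$ is identified with the pullback of its fibre at $1$.

\begin{lemma}\label{phi}
An isotrivial complex $G$ on $B\times\Aff^1$ has a natural specialisation map $G_0\to G_1$ on $B$. The formation of this map, and of its cone $\Phi(G)$, commutes with pullback and with $R\pi_!$ in the variable $B$.
\end{lemma}

\begin{proof}
The nearby cycles of $G$ at $0$ are $G_1$, and $\Phi(G)$ is the complex of vanishing cycles. It suffices to check the compatibilities when $G$ is supported over $0$ and when $G_0=0$. Both cases are clear.
\end{proof}

For an isotrivial $\pi:Y\to\Aff^1$ and an isotrivial complex $G$ on $Y$, put $\Phi(Y,G)=\Phi(R\pi_!G)$. If $\pi$ is smooth of relative dimension $d$, put $\Phi_i(Y)=H^{2d-i}\Phi(Y,\QQ_\ell)$. This group vanishes for $i<0$. Ignoring Tate twists, we have an exact sequence
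\begin{equation}\label{ses}
0\to\coker\big(H_i(Y_0)\to H_i(Y_1)\big)\to\Phi_i(Y)\to\ker\big(H_{i-1}(Y_0)\to H_{i-1}(Y_1)\big)\to0.
\end{equation}

Let $V_e$ be the space of $(N+1)$-tuples of polynomials in $t$ of degree at most $he$.

\begin{lemma}\label{betti}
Let $M$ be the variety of $m$-free maps of degree $e\geq1$ with prescribed values at a non-empty finite set of points, where $m\geq1$. Then $\sum_j\dim H_c^j(M)\leq C^e$ for a constant $C$.
\end{lemma}

\begin{proof}
We may assume that one of the points is $\infty$. Represent $f$ by $x\in V_e$ with a fixed leading coefficient. The other point conditions are linear in $x$. Introduce polynomials $z_i$ of degree less than $he$ with $\sum x_iz_i=1$. Introduce also $n$ sections of $f^*T_X(1-m)$ whose values at $\infty$ form a fixed basis. The $z_i$ exist exactly when the $x_i$ are coprime, and the sections exactly when $f$ is $m$-free. The resulting variety is an affine space bundle over $M$.

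The map $v\mapsto x\wedge v$ identifies $T_X$ with the subbundle of $\bigwedge^2k^{N+1}\otimes\mathcal O(2)$ killed by wedging with $x$ and by contraction with the differentials of the equations of $X$. Our bundle is therefore cut out by $O(e)$ equations of bounded degree in $O(e)$ affine variables. By Katz \cite[Theorem 12]{Katz}, the sum of its compactly supported Betti numbers is at most exponential in the number of variables and equations.
\end{proof}

\section{Quasi-maps}\label{quasi}

Let $Q_e\subset\PP(V_e)$ be the scheme of solutions to the equations of $X$. A point $x\in Q_e$ is the product of a binary form of degree $h\beta$ and a map $g\in\Mor_{e-\beta}$. We call the zeros of the form the \emph{base points} of $x$, and $g$ its \emph{handle}. The sections of $\cE_x=g^*\hT(h\beta)$ are the elements of $V_e$ killed by the Jacobian matrix at $x$.

Put
$$
K=(n+1)(2n+3)+1,\qquad C_1=(n+1)hK+1,\qquad K'=8hd_1C_1+K+2.
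$$
We take $\varepsilon$ small in terms of these numbers and of $a_0,c_1$. Fix a large integer $E$, and set
$$
m=\lceil\varepsilon E\rceil+1,\qquad l=\lfloor\varepsilon E/(K+1)\rfloor.
$$
Then $(K+1)l<m<(K+2)l$, and in degree $E$ the $m$-free maps are the sufficiently free ones. Define the \emph{defect} of $x\in Q_e$ by
\begin{align*}
\df(x)&=h^0(\cE_x(-K'l))-re-(n+1)(1-K'l)\\
&=((n+1)h-r)\beta+h^1(\cE_x(-K'l)).
\end{align*}
It is upper semicontinuous. We call $x$ \emph{good} if $\df(x)\leq2C_1l$, and indicate good loci by a superscript $\circ$. Since $r\leq n+1$, both $\beta$ and $h^1(\cE_x(-K'l))$ are at most $2C_1l$ for good $x$. It follows that
\begin{equation}\label{goodfree}
H^1(\cE_x(-j))=0\qquad\text{for }j\leq3hd_1\beta+(K+2)l.
\end{equation}
In particular, the handle of a good point is $(K+2)l$-free.

A \emph{condition} $\Sigma$ is an effective divisor on $\Aff^1$, of degree $|\Sigma|$, together with a morphism from it to $X$. Let $M_e(y,\Sigma)$ be the variety of $m$-free maps of degree $e$ which extend this morphism and send $\infty$ to $y$. If $|\Sigma|<m$, it is smooth of dimension $re-n|\Sigma|$. Unless stated otherwise, we assume that
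\begin{equation}\label{range}
|e-E|+|\Sigma|\leq\eta E,
\end{equation}
where $\eta$ is small enough. The letter $c$ denotes a positive constant which may change from line to line, but is independent of $\eta$.

\subsection{The defect}
Choose distinct $t_1,\dots,t_{K'}\in k^*$. Over an algebraic closure of $k((w))$, consider the set of points
$$
P=\{w^{-i}t_j:1\leq i\leq l,\ 1\leq j\leq K\}\subset\Aff^1.
$$
Let $\widetilde Q\subset Q_e\times X^P$ be the closure of the graph of the evaluation map $\Mor_e\to X^P$. The next lemma controls all degrees by means of finitely many.

\begin{lemma}\label{key}
There is a constant $c_0>0$ such that the following holds when $|e-E|\leq E/4$. Let $Y\subset\widetilde Q$ be irreducible, of dimension at least $re-c_0E$, and suppose that its image in $X^P$ has codimension at most $c_0E$. Then the generic point of $Y$ has defect at most $C_1l$.
\end{lemma}

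\begin{proof}
We degenerate $\PP^1$ to a chain. Write $e=e_1+\dots+e_l$, with each $e_i$ within a factor $2$ of $(K+1)/\varepsilon$, and put $n_i=h(e_1+\dots+e_i)$. Let $\varphi$ be the continuous function with $\varphi(0)=0$ and slope $-i$ on $[n_{i-1},n_i]$. For $x=\sum x_jt^j$, use the coordinates $\xi_j=w^{\varphi(j)}x_j$, and take the flat limit of $Y$ at $w=0$. Some component $Y_0$ of the limit has the same dimension as $Y$, and an image in $X^P$ of the same dimension as that of $Y$.

Let $(\xi,z)$ be the generic point of the cone over $Y_0$, where $z=(z_{ij})\in X^P$. Put
$$
x^{(i)}=\sum_{n_{i-1}\leq j\leq n_i}\xi_j\tau^{j-n_{i-1}}\in V_{e_i}.
$$
Up to a power of $\tau$, this is the limit of $x(w^{-i}\tau)$ after rescaling. If it is non-zero, it is thus a quasi-map, with a handle $g_i$ of degree $e_i-\beta_i$, say.

The point $(\xi,z)$ is also a limit of morphisms $f$. Take the stable limit of $(f,wt,\dots,w^lt):\PP^1\to X\times(\PP^1)^l$, marked at $P$. Counting the zeros of a general linear form in $x$ gives the following description. If $x^{(i)}\neq0$, the limit has a component $g_i$. To each base point of $x^{(i)}$ in $\Gm$ is attached a tree of some degree $a$, the multiplicity being $ha$. The point $z_{ij}$ equals $g_i(t_j)$ or lies on the tree attached at $t_j$. Suppose that $x^{(i)}$ and $x^{(i+1)}$ are both non-zero. If $\xi_{n_i}\neq0$, then $g_i(\infty)=g_{i+1}(0)$. Otherwise these points are joined by a tree of degree $a\geq1$, where $ha$ is the sum of the two multiplicities there.

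Call $i$ \emph{special} if $(z_{i1},\dots,z_{iK})$ is not generic in $X^K$. There are at most $c_0E$ special indices. Call a non-special index \emph{heavy} if $x^{(i)}=0$ or $\beta_i\geq K-1$, and \emph{light} otherwise. We bound the transcendence degree of $(\xi,z)$ over $k$ by adding up contributions. A special index contributes at most $re_i+n+1+nK$.

Let $i$ be non-special, and consider a base point in $\Gm$ with a tree of degree $a$. It contributes at most $\min\{n,ra-1\}$ once $g_i$ is given. If it is not one of $t_1,\dots,t_K$, only its position counts, and $ra\geq2$. If it is $t_j$, we must count $z_{ij}$. We may assume that $z_{ij}$ lies on a non-constant component, of degree $a''$, reached from $g_i(t_j)$ by a chain of degree $a'$. This component is free, since $z_{ij}$ is generic. Lemma \ref{bounded}(2) gives the bound $ra'+(ra''-1)$, as required. Now $\min\{n,ra-1\}\leq ran/(n+1)$, so a heavy index contributes at most
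$$
r(e_i-\beta_i)+n+1+\frac{r\beta_in}{n+1}\leq re_i+n+1-(2n+3).
$$
The last bound also holds if $x^{(i)}=0$, because the contribution is then at most $nK$ and $\varepsilon$ is small.

If $i$ is light, at least two of $t_1,\dots,t_K$ are not base points, so $g_i$ is very free. Consider a maximal run of consecutive light indices. First choose its nodes, in order, including the two ends. An end, or a node with $\xi_{n_i}\neq0$, is a point of $X$ and contributes at most $n$. Any other node is a point of $\Mbar_{0,2}(X,a)$ together with a relative scalar, and contributes at most $ra+n$. Next choose the handles. Given its end points, $g_i$ contributes at most $r\deg g_i-n$. Adding the base points and one overall scalar, we find that the run contributes at most $r\sum e_i+n+1$.

If equality holds at $g_i$ and at both adjacent nodes, then $g_i$ is generic in $\Mor_{e_i-\beta_i}$, by Lemma \ref{bounded}(1). We may therefore subtract half the number of non-generic handles from the last bound.

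Let $I_1,I_2,I_3$ count the special indices, the heavy indices and the light indices with non-generic handle. There are at most $I_1+I_2+1$ runs, so
$$
\dim Y\leq re+n+(nK+2n+2)I_1-I_2-\tfrac12I_3.
$$
Hence $I_1+I_2+I_3=O(c_0E+1)$.

At the generic point $x$ of $Y$, compute $h^0(\cE_x(-K'l))$ by requiring sections to vanish at the points $w^{-i}t_j$ with $j\leq K'$. In the coordinates $\xi_j$, this space has a limit of the same dimension. The limit embeds in the sum over $i$ of the spaces of $v\in V_{e_i}$ which are killed by the Jacobian matrix at $x^{(i)}$ and vanish at $t_1,\dots,t_{K'}$. For a light index with generic handle, Lemma \ref{bounded}(3) shows that this space has dimension
$$
r(e_i-\beta_i)+(n+1)(h\beta_i-K'+1)\leq re_i-(n+1)K'+(n+1)hK.
$$
For the other indices its dimension is $O(1)$. Thus $\df(x)\leq(n+1)hKl+O(c_0E+1)$, which is at most $C_1l$ if $c_0$ is small.
\end{proof}

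\begin{lemma}\label{negl}
\begin{enumerate}
\item The maps of defect greater than $C_1l$ have codimension at least $cE$ in $M_e(y,\Sigma)$.
\item There is a closed set $Z'\subset X^P$ of codimension at least $cE$ such that, for $z\notin Z'$, the points $(x,z)\in\widetilde Q$ with $x$ not good form a set of dimension at most $re-nKl-cE$.
\end{enumerate}
\end{lemma}

\begin{proof}
The $m$-free locus is smooth over $X^P$, so the image of a subvariety has codimension at most that of the subvariety. Hence Lemma \ref{key} and \eqref{range} give (1). In (2), each component of the non-good locus has either an image of codimension greater than $c_0E$, or dimension less than $re-c_0E$. In the second case, the fibres of dimension greater than $re-nKl-c_0E/2$ lie over a set of codimension at least $c_0E/2$.
\end{proof}

\subsection{A family of quasi-maps}\label{family}
Let $b\in\{a_0,a_0+1\}$ and $\vartheta\in T_b(k)$. Put $y'=\vartheta(0)$ and $y=\vartheta(\infty)$, and lift $\vartheta$ to $\hat\vartheta\in V_b$. Let $\cC$ be the blow-up of $\PP^1\times\Aff^1$ at $(\infty,0)$, and let $u$ be the coordinate on $\Aff^1$. The fibre $\cC_0$ is the union of $\PP^1$ and an exceptional curve with coordinate $ut$. The expressions
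$$
\sum_{j\leq he}\xi_jt^j+t^{he}\sum_{he<j\leq h(e+b)}\xi_j(ut)^{j-he}
$$
are the $(N+1)$-tuples of sections of a line bundle with degrees $he$ and $hb$ on these components. Let $\xi^+\in V_b$ consist of the last $hb+1$ coefficients.

The solutions in $V_b$ with the same leading coefficient as $\hat\vartheta$ form a scheme which is smooth of dimension $rb$ at $\hat\vartheta$. Choose an affine-linear map $\psi:V_b\to\Aff^{rb}$ which vanishes at $\hat\vartheta$ and is \'etale on this scheme there. Let $\cQ_e$ be the scheme of triples $(u,\xi,\zeta)$ such that $\xi$ satisfies the equations of $X$ on $\cC_u$, has the same leading coefficient as $\hat\vartheta$, and satisfies $\psi(\xi^+)=u\zeta$. We delete from $\cQ_e$ the closed set where $u=0$ and $\xi^+\neq\hat\vartheta$.

The family $\cQ_e\to\Aff^1$ is isotrivial. Its fibres over $0$ and $1$ are
$$
\{x\in Q_e:x(\infty)=y'\}\times\Aff^{rb}\qquad\text{and}\qquad\{x\in Q_{e+b}:x(\infty)=y\},
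$$
where no base point is allowed at $\infty$. The defect of $x$ is upper semicontinuous on $\cQ_e$, because the exceptional curve adds exactly $rb$ to the dimension of the kernel of the Jacobian matrix.

Let $\cM_e(\Sigma)\subset\cQ_e$ be the locus where $x$ has no base points, is $m$-free and satisfies $\Sigma$. By the deformation theory of maps, it is smooth over $\Aff^1$. It is isotrivial, with fibres
$$
M_e(y',\Sigma)\times\Aff^{rb}\qquad\text{and}\qquad M_{e+b}(y,\Sigma).
$$

\subsection{Local models}
We adapt Drinfeld's construction \cite{Dri}. Let $x_0\in V_e$ represent a good point with handle $g$, and let $t$ be a local coordinate at $p\in\PP^1(k)$. Choose $N-n$ equations $F$ of $X$, and a splitting $x=(x',x'')$ of the coordinates, such that $J=\partial F/\partial x''$ is a square matrix whose determinant $\Delta$ does not vanish at $g(p)$. The order $\nu$ of $\Delta(x_0)$ at $p$ is $d_1$ times the multiplicity of $p$ as a base point. Let $\mu\geq0$, with $\mu+\nu\geq1$.

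Let $\cB_p$ be the scheme of triples $(D,\ x'\bmod t^\mu D^3,\ x''\bmod t^\mu D^2)$, where $D$ is monic of degree $\nu$, such that
$$
\Delta\equiv0\bmod D,\qquad F\equiv0\bmod t^\mu D^2,\qquad\adj(J)F\equiv0\bmod t^\mu D^3.
$$
Given the first two congruences, the third does not depend on the representatives. The choice of a monic factor $D$ of $\Delta(x)$, coprime to its cofactor, defines an \'etale neighbourhood of $x_0$ which maps to $\cB_p$. At $x_0$ we take $D=t^\nu$.

\begin{lemma}\label{model}
Let $p$ run over a finite set containing the base points of $x_0$, and suppose that $\sum\mu_p<(K+1)l$. Then the map from the \'etale neighbourhood of $x_0$ in the cone over $Q_e$ to $\prod\cB_p$ is smooth at $x_0$. Likewise, $\cQ_e$ is smooth over $\Aff^1\times\prod\cB_p$ near a good point, if the points $p$ lie in $\Aff^1$.
\end{lemma}

\begin{proof}
Let $\mathcal A\to\mathcal A/I$ be a small extension of Artin local $k$-algebras. Suppose that we are given a deformation $x$ of $x_0$ over $\mathcal A/I$, and a lift to $\mathcal A$ of its image in $\prod\cB_p$. Away from the points $p$, the solution $x$ lifts locally, since $X$ is smooth.

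At $p$, choose $x',\tilde x''$ over $\mathcal A[[t]]$ lifting both sets of data. Then $\Delta(x',\tilde x'')$ is $D$ times a unit. Substitute $x''=\tilde x''+t^\mu D^2z$ in $F=0$, multiply by $\adj J(x',\tilde x'')$, and divide by $t^\mu D^3$. We obtain an equivalent equation
$$
\alpha+\alpha'z+t^\mu D\,G(z)=0,
$$
where $\alpha'$ is a unit and $G$ is polynomial. As $t^\mu D$ is topologically nilpotent, this has a unique solution, which vanishes modulo $I$. Each remaining equation of $X$ lies in the ideal $(F)$ after multiplication by a form not vanishing at $g(p)$. The value of this form is not a zero divisor in $\mathcal A[[t]]$, so those equations hold too.

The local lifts therefore form a torsor under $\mathcal T\otimes I$, for a coherent sheaf $\mathcal T$ with
$$
\cE_{x_0}\Big(-\sum(\mu_p+3\nu_p)p\Big)\subset\mathcal T\subset\cE_{x_0}.
$$
By \eqref{goodfree}, $H^1(\mathcal T(-1))=0$. So there is a global lift, even with a prescribed value at one further point. This also deals with $\cQ_e$ when $u\neq0$.

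On $\cC_0$, we use in addition that $H^1(\vartheta^*\hT(-1))=0$. The scheme of pairs $(u,\xi)$ is then smooth over $\Aff^1\times\prod\cB_p$. The vanishing of $H^1(\mathcal T(-1))$ shows that $d\psi$ is surjective on its relative tangent space, so it is smooth over $\Aff^1\times\Aff^{rb}\times\prod\cB_p$. Finally, $\cQ_e$ is open in the base change along $(u,\zeta)\mapsto(u,u\zeta)$.
\end{proof}

Put $A=3a_0+2$ and $\kappa=(N+1)hA$, and assume that $0\notin\Sigma$. Let $\iota:\Lambda\to\PP(V_e)$ be the linear subspace $t^{hA}\mid x$, of codimension $\kappa$. Define
$$
\cK=\iota^!\QQ_{M_e(y,\Sigma)},\qquad S_a=\{t^{ha}g:g\in M_{e-a}(y,\Sigma)\}^\circ\quad(a\geq A).
$$
We use the same notation on $\cQ_e$, with $\cM$ in place of $M$.

\begin{lemma}\label{local}
The following statements hold on the good locus.
\begin{enumerate}
\item The stalks of $\cK$ vanish outside $\bigcup S_a$. This remains true if values at $P$ are added to $\Sigma$.
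\item The formation of $\cK$ commutes with restriction to the fibres of evaluation at $P$. On $\cQ_e$, it commutes with restriction to the fibres of $u$.
\item On $\cQ_e$, the cohomology sheaves of $\cK$ are constant on each geometric fibre of the map which sends $t^{ha}g\in S_a$ to the jet of $g$ modulo $t^{4hd_1a}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma \ref{model} to $0$, the base points, and the points at which conditions are imposed. Take $\mu_0=hA$, and let $\mu_p$ be the order of the condition at any other $p$. Near $x_0$, every base point is a root of some $D_p$. So the space of maps is the inverse image of a product $\cB_0^+\times\cB'$, where $\cB_0^+\subset\cB_0$ is the open set on which $x$ and $D$ have no common zero, and $\cB'\subset\prod_{p\neq0}\cB_p$ is locally closed. Also, $\Lambda$ is the inverse image of a closed set $\iota_0:\Lambda_0\to\cB_0$. By smooth base change and the K\"unneth formula, $\cK$ is the pullback of
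$$
\iota_0^!\QQ_{\cB_0^+}\boxtimes\QQ_{\cB'}.
$$
This gives (1) and (2).

Along a fibre as in (3), we may use the same $F$ and $D=t^\nu$ throughout. The whole fibre then lifts to one \'etale neighbourhood. Its map to $\cB_0$ has the form $x\mapsto\lambda(x)x_0$, where $\lambda(x)$ is a truncated unit power series depending regularly on $x$. Multiplication by a variable polynomial coprime to $tD$ preserves $\cB_0^+$ and $\Lambda_0$. Hence $\iota_0^!\QQ_{\cB_0^+}$ has constant cohomology sheaves along this orbit.
\end{proof}

\subsection{A Lefschetz theorem}
The non-good locus may have small codimension in the closure of $M_e(y,\Sigma)$, because of accumulating subvarieties. We avoid it by working over $X^P$.

\begin{lemma}\label{lef}
Let $M=M_e(y,\Sigma)$ and $d=re-n|\Sigma|$. Then $H_c^j(\Lambda^\circ,\cK)\to H_c^j(M)$ is an isomorphism for $j\geq2d-cE$.
\end{lemma}

\begin{proof}
By Lemma \ref{negl}(1), we may replace $M$ by $M^\circ$. Extend the ground field so that $P$ is defined. By Lemma \ref{local}(1), we may restrict to good points with no base point in $P$. Let $G$ be the cone of $R\ev_!\iota_*\cK\to R\ev_!\QQ_{M^\circ}$ on $X^P$.

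Let $z\notin Z'$ be a geometric point. Let $M_z$ be the fibre of $M$, of dimension $d_z=d-nKl\geq E/2$, and put $\cK_z=\iota^!\QQ_{M_z}$. By Lemma \ref{local}, $G_z$ is the cone of
$$
R\Gamma_c(\Lambda^\circ,\cK_z)\to R\Gamma_c(M_z^\circ).
$$
The non-good part of the closure of $M_z$ has dimension at most $d_z-cE$, by Lemma \ref{negl}(2). By the first part of Lemma \ref{artin}, restoring it changes neither side in degrees greater than $2d_z+\kappa+1-cE$. The second part of that lemma now shows that $G_z$ lies in degrees at most $2d_z-cE$. So $G$ has level at most $2d-cE$ outside $Z'$.

The varieties $M^\circ$ and $S_a$ are smooth over $X^P$, so their parts over $Z'$ have dimension at most $d-cE$. By Lemma \ref{artin} again, $G$ has level at most $2d-cE$ on $Z'$ as well.
\end{proof}

\section{Homological stability}\label{stability}

\subsection{Gluing maps}
Let $C\to B$ be a family of nodal curves of genus zero. Suppose that it has a degree one map to $\PP^1$, which is an isomorphism near $\Sigma$, and a smooth marked point over $\infty$. Let $Y\to B$ be smooth. Consider a family $C\times_BY\to X$ of maps of degree $e$ which satisfy $\Sigma$ and send the marked point to $y$. The point $y$ and the values on $\Sigma$ may vary over $B$. Assume that each map is $m$-free on the component dominating $\PP^1$ and free on the others. Here $m$ may be any integer greater than $|\Sigma|$.

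\begin{lemma}\label{smoothing}
There is a natural map $\cH_j(Y/B)\to\cH_j(M_e(y,\Sigma)/B)$. It commutes with base change, and is the obvious map wherever $C$ is smooth.
\end{lemma}

\begin{proof}
The marked curves $C\to\PP^1$ form a smooth algebraic stack $\mathfrak M$, in which $C=\PP^1$ is a dense open point. Let $B'$ be the space of values at the marked point and on $\Sigma$. Consider the maps $f:C\to X$ for which $H^1$ of $f^*T_X$ vanishes both after twisting by $\mathcal O_{\PP^1}(-m)$ and after twisting down by $\Sigma$ and the marked point. They form a smooth family over $\mathfrak M\times B'$, which contains our maps. Let $\cH$ be its $j$-th homology sheaf, and let $o:B'\to\mathfrak M\times B'$ be the open immersion. Since $\mathfrak M$ is smooth, $o_*o^*\cH$ is the pullback of $o^*\cH$ from $B'$. The required map is induced by $\cH\to o_*o^*\cH$.
\end{proof}

A \emph{path} from $y'$ to $y$ is a two-pointed genus zero stable map with free components, whose marked points go to $y'$ and $y$. Attaching a path of degree $a$ at $\infty$ gives a map
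$$
H_j(M_e(y',\Sigma))\to H_j(M_{e+a}(y,\Sigma)).
$$
By Lemma \ref{smoothing}, this map is constant in connected families of paths from $y'$ to $y$. Applying the lemma to a smoothing of the first path shows that concatenation of paths corresponds to composition of maps. Write $\st$ for the map given by the path $\vartheta$ of Section \ref{family}. It is the specialisation map of the family $\cM_e(\Sigma)$.

\begin{proposition}\label{prop}
If $|e-E|+|\Sigma|+j\leq\eta E$, with $\eta$ small enough, then
$$
\st:H_j(M_e(y',\Sigma))\to H_j(M_{e+b}(y,\Sigma))
$$
is an isomorphism.
\end{proposition}

We shall compare $\st$ with gluing at a geometric generic point $p$ of $\PP^1$. Let
$$
\cW_{e,a}=\cM_e(\Sigma)\times_XT_a,
$$
where $\cM_e(\Sigma)$ maps to $X$ by evaluation at $p$. This is a smooth isotrivial family, whose specialisation map we also denote by $\st$. On the homology of each fibre there are two maps. The map $\pr$ is induced by the projection to $\cM_e(\Sigma)$. The map $\gl$, with values in the homology of the fibre of $\cM_{e+a}(\Sigma)$, is obtained by attaching the second curve at $p$ and applying Lemma \ref{smoothing}.

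\begin{lemma}\label{slide}
Let $A\leq a\leq\kappa$. On the fibres over $0$ and $1$, there are sections $\sigma$ of $\pr$ with $\st\circ\sigma=\sigma\circ\st$. Over $0$, the map $\gl\circ\sigma$ vanishes on the kernel of $\st$. Over $1$, its image lies in the image of $\st$.
\end{lemma}

\begin{proof}
Join two copies $\vartheta_1,\vartheta_2$ of $\vartheta$ at the same point $z_0$ of each, and attach a member of $T_{a-2b}$ to $\vartheta_2$. Mark the resulting curve at a variable point $z$ of $\vartheta_1$. By Lemma \ref{smoothing}, with $m=2$, we obtain a section $\omega$ of the sheaf $\vartheta^*\cH_0(T_a/X)$ on $\PP^1$. Each $\omega(z)$ is the class of a point.

Consider the smooth scheme over $\cC$ whose fibre over $z\in\cC_u$ consists of the pairs $(f,\tau)\in\cM_e(\Sigma)_u\times T_a$ with $f(z)=\tau(\infty)$. Let $\cR$ be its $j$-th homology sheaf. Write $\cR_0$ for the restriction of $\cR$ to $\PP^1\subset\cC_0$, and $\cR_1$ for its restriction to $\cC_1$. Over $u\neq0$, the sheaf $\cR$ is the pullback of $\cR_1$. Lift $p$ to the strict henselisation of $\PP^1$ at $\infty$. For a class $\alpha$ on the fibre of $\cM_e(\Sigma)$ over $0$, define $\sigma(\alpha)$ to be the value at $p$ of the germ $\alpha\otimes\omega(0)\in(\cR_0)_\infty$. Over $1$, use $\alpha\otimes\omega(\infty)\in(\cR_1)_\infty$ instead. Clearly $\pr\circ\sigma=1$.

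For $\alpha$ on the fibre over $0$, the product $\alpha\otimes\omega$ is a section of $\cR$ on the exceptional curve. By proper base change, it extends over the inverse image of the strict henselisation of $\PP^1\times\Aff^1$ at $(\infty,0)$. Over $u\neq0$, this extension is the pullback of a germ in $(\cR_1)_\infty$. Restricting to the strict transform of $\infty\times\Aff^1$ identifies the germ as $\st(\alpha)\otimes\omega(\infty)$. Restricting to $p\times\Aff^1$ then gives $\st(\sigma\alpha)=\sigma(\st\,\alpha)$.

Next let the point of attachment vary in $\PP^1\setminus\Sigma$, inserting a contracted component when it reaches $\infty$. Lemma \ref{smoothing} shows that $\gl\circ\sigma$ is given by a path with both marked points on a contracted component. To this is attached the curve constructed above, at $z=0$ or $z=\infty$ respectively.

Slide $z_0$ to $z$, so that $\vartheta_1$ and $\vartheta_2$ both meet the contracted part. Rearrange that part, and slide them apart again with one marked point on each. Finally, move their node to the opposite end of $\vartheta$. All components stay free. Over $0$ we arrive at a path beginning with $\vartheta$, and over $1$ at a path ending with $\vartheta$. This proves the last two claims.
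\end{proof}

\subsection{Treatment of the boundary}
Extend $k$ and translate $t$ so that $p=0$; this does not affect the maps $\st$, $\pr$ and $\gl$. Let $d$ be the relative dimension of $\cM_e(\Sigma)$.

For $A\leq a\leq\kappa$, introduce a second parameter $v$ by writing $\xi_j=v^{ha-j}\xi_j'$ for $j<ha$. As in Section \ref{family}, this amounts to blowing up the locus $t=v=0$. We obtain a smooth isotrivial family $\mathcal G_a$ over the $v$-line, with fibres $\cW_{e-a,a}$ over $0$ and $\cM_e(\Sigma)$ over $1$. It maps to $\cQ_e$, and the map $\pi$ on $\cW_{e-a,a}$ sends $(g,\tau)$ to $t^{ha}g$. Lemma \ref{phi} gives a morphism
$$
R\pi_!\QQ_{\cW_{e-a,a}}\to\QQ_{\cM_e(\Sigma)},
$$
which induces $\gl$ on the homology of each fibre of $u$. Its source is supported on $\Lambda$, so it factors through $\cK$. Let $\cK'$ be the cone of
$$
\bigoplus_{A\leq a\leq\kappa}R\pi_!\QQ_{\cW_{e-a,a}}\to\cK.
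$$

\begin{lemma}\label{level}
On each fibre of $u$, the restriction of $\cK'$ to $S_a$ has level at most $2d-\delta_a$, where $\delta_a=\max\{1,a-\kappa\}$.
\end{lemma}

\begin{proof}
By Lemma \ref{local}(2) we may work on the fibre, and we may ignore the factor $\Aff^{rb}$. Write $M$ for the space of maps. We have $\dim S_a=d-ra$. If $a>\kappa$, then $\cK'=\cK$ on $S_a$, and the claim follows from Lemma \ref{artin}.

Let $a\leq\kappa$. Let $G$ be the closure of $M$ in the coarse space of stable maps to $X\times\PP^1$ which have degree one over $\PP^1$ and a marked point over $0$. There is a proper map from $G$ to the space of quasi-maps, which replaces vertical trees by base points \cite{Giv} and is an isomorphism over $M$. Let $\iota':\partial\to G$ be the inverse image of $\Lambda$. Then $\cK$ is the direct image of $\iota'^!\QQ_M$.

Locally on the moduli stack, $\partial$ is the zero set of a single function. This is the product of the smoothing parameters of those nodes which separate the horizontal component from a tree of degree at least $A$ containing the marked point. The inclusion of $G\setminus\partial$ is therefore affine, and Lemma \ref{artin} gives
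\begin{equation}\label{perv}
j+\dim\supp H^j(\iota'^!\QQ_M)\leq d+1.
\end{equation}

The part of $\partial$ over $S_a$ lies in $S_a\times_X\Mbar_{0,2}(X,a)$, which has dimension $d-1$. Let $U$ be the open set on which the tree is a single very free curve, immersive at the marked point. Since $S_a\to X$ is smooth and $\Mbar_{0,2}(X,a)$ is irreducible, the complement of $U$ has dimension at most $d-2$.

Along $U$, the space $G$ is smooth and $\partial$ is a smooth divisor. The map $\mathcal G_a\to G$ is there, \'etale locally, the product of an identity map with
$$
\Aff^1\times\Gm\to\Aff^1,\qquad(v,\lambda)\mapsto v\lambda,
$$
where $\lambda$ rescales the attached curve. In this model both sides of our morphism are $R\Gamma_c(\Gm)$, and it is an isomorphism. On the complement of $U$, the target has level at most $2d-1$ by \eqref{perv}, and the source has level at most $2d-2$. Pushing forward to $S_a$ completes the proof.
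\end{proof}

\subsection{Proof of Proposition \ref{prop}}
Let $C_2$ be a large constant. We prove by induction on $i$, for all fields $k$ at once, that
\begin{equation}\label{claim}
\Phi_i(\cM_e(\Sigma))=0\qquad\text{whenever}\qquad|e-E|+|\Sigma|+C_2(i+1)\leq\eta E.
\end{equation}
By \eqref{ses}, this gives the proposition with a smaller $\eta$. The claim is trivial for $i<0$. Below, whenever we lower $i$ by $\delta\geq1$, we change $e$ and $|\Sigma|$ by only $O(\delta)$. So the induction hypothesis applies if $C_2$ is large enough.

\emph{Step 1. For all $a\geq A$ we have $H^{2d-i}\Phi(S_a,\cK')=0$.}
If $\delta_a>i$, this follows from Lemma \ref{level}. Otherwise let $B$ be the space of jets of maps to $X$ modulo $t^{4hd_1a}$, and let $G$ be the compactly supported direct image of $\cK'|_{S_a}$ on $B\times\Aff^1$. Note that $a\leq(\kappa+1)\delta_a$.

Let $\gamma$ be a geometric point of $B$, whose image has closure of dimension $d_\gamma$. The fibre $F$ of $S_a$ over $\gamma$ is open in $\cM_{e-a}(\Sigma+\gamma)$, which has relative dimension $d_F$, say. We have $\df(t^{ha}g)\leq\df(g)+(n+1)ha$. By Lemma \ref{negl}(1), the complement of $F$ thus has codimension at least $cE$ in each fibre. By induction, $\Phi_{i'}(F)=0$ for $i'\leq i-\delta_a$. The same holds for each connected component of $F$.

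On such a component, $H^j(\cK')$ is an extension of constant sheaves. This follows from Lemma \ref{local}(3), since $R\pi_!\QQ_{\cW_{e-a,a}}$ is pulled back from $X$. If $H^j(\cK')$ is non-zero there, Lemma \ref{level} gives $j\leq2d-\delta_a-2d_F-2d_\gamma$. Hence the stalk $\Phi(G)_\gamma=\Phi(F,\cK')$ lies in degrees less than
$$
(2d-\delta_a-2d_F-2d_\gamma)+(2d_F-i+\delta_a)=2d-i-2d_\gamma.
$$
So $\Phi(G)$ has level less than $2d-i$. As $\Phi(S_a,\cK')=R\Gamma_c(B,\Phi(G))$ by Lemma \ref{phi}, Step 1 follows.

By Lemma \ref{local}(1), we deduce that $H^{2d-i}\Phi(\Lambda^\circ,\cK')=0$. By Lemma \ref{lef}, applied to both fibres, $H^{2d-i}\Phi(\Lambda^\circ,\cK)=\Phi_i(\cM_e(\Sigma))$. Therefore
\begin{equation}\label{surj}
\gl:\bigoplus_{A\leq a\leq\kappa}\Phi_i(\cW_{e-a,a})\to\Phi_i(\cM_e(\Sigma))\quad\text{is surjective.}
\end{equation}

\emph{Step 2. The map $\pr:\Phi_i(\cW_{e-a,a})\to\Phi_i(\cM_{e-a}(\Sigma))$ is an isomorphism.}
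Let $G$ now be the compactly supported direct image of $\QQ_\ell$ under the evaluation map $\cM_{e-a}(\Sigma)\to X\times\Aff^1$ at $p$, and let $d'$ be the relative dimension of this map. By induction, $\Phi(G)$ lies in degrees at most $2d'-i$. Put $\mathcal V=H^{2d'-i}\Phi(G)$. By Lemma \ref{phi} and the projection formula, $\pr$ is the map
$$
H_c^{2n}(X,\mathcal V\otimes\cH_0(T_a/X))\to H_c^{2n}(X,\mathcal V).
$$
Both groups can be computed on any dense open subset of $X$. By Lemma \ref{bounded}(3), there is one on which $\cH_0(T_a/X)=\QQ_\ell$.

\emph{Step 3. Conclusion.}
Put $\Theta_a=\gl\circ\pr^{-1}:\Phi_i(\cM_{e-a}(\Sigma))\to\Phi_i(\cM_e(\Sigma))$. By Lemma \ref{slide}, $\sigma$ induces sections of $\pr$ on the two outer terms of \eqref{ses}. By Step 2, $\pr$ is then bijective on both terms, with inverse $\sigma$. So $\Theta_a$ respects \eqref{ses} and acts on the outer terms through $\gl\circ\sigma$. By Lemma \ref{slide}, this is zero on each of them. Hence every composite $\Theta_a\Theta_{a'}$ vanishes.

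On the other hand, Steps 1 and 2 also apply with $e-a$ in place of $e$. Using \eqref{surj} twice, we see that the images of these composites span $\Phi_i(\cM_e(\Sigma))$. This proves \eqref{claim}.\qed

\section{The main term}\label{mainterm}

Fix $s\geq1$ distinct points of $\PP^1$. Let $\cH_j(e)$ be the $j$-th homology sheaf, on $X^s$, of the space of $m$-free maps of degree $e$. We decrease $\eta$ as necessary, and in particular assume that any $E\geq\eta^{-1}$ is large enough for the preceding sections.

\begin{lemma}\label{constant}
If $|e-E|+s+j\leq2\eta E$, then $\cH_j(e)$ is a constant sheaf.
\end{lemma}

\begin{proof}
Any of the $s$ points can be moved to $\infty$. Attach a variable member of $T_b$ at each of them in turn. By Lemma \ref{smoothing} and Proposition \ref{prop}, we get an isomorphism
\begin{equation}\label{transport}
\ev_0^*\cH_j(e-sb)\cong\ev_\infty^*\cH_j(e)
\end{equation}
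on $T_b^s$. Thus $\ev_\infty^*\cH_j(e)$ is constant on each fibre of $\ev_0$. These fibres are smooth over $X^s$ under $\ev_\infty$, since the curves are very free, and their images cover $X^s$. So $\cH_j(e)$ is locally constant. It is constant because $X^s$ is simply connected.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stab}]
Take $E=e$. Lemma \ref{constant} gives the independence of the $y_i$. Proposition \ref{prop}, with $b=a_0$ and $b=a_0+1$, identifies the stalks of $\cH_j(E)$, $\cH_j(E-a_0)$ and $\cH_j(E+1)$. In degree $E+1$, the sufficiently free maps form an open subset of the $m$-free maps, containing all the good ones by \eqref{goodfree}. By Lemma \ref{negl}(1), the two spaces have the same homology in our range.
\end{proof}

From now on $X$ is defined over $\Fq$. Let $Z$ be a set of closed points of total degree $s$, and let $Y_Z$ be the $\Fq$-variety of maps $Z\to X$. This is a form of $X^s$, with $Y_Z(\Fq)=\prod_{v\in Z}X(\mathbb F_v)$. The sheaf $\cH_j(e)$ is defined on $Y_Z$, and is geometrically constant by Lemma \ref{constant}. Hence Frobenius has the same trace on it at every point of $Y_Z(\Fq)$.

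If $Z=\{\infty\}$, then \eqref{transport} is defined over $\Fq$, and $T_b$ is geometrically connected. The identifications in the last proof therefore respect Frobenius. So there are numbers $t_j$ with the following property: for all $y\in X(\Fq)$ and $e\geq(j+1)/\eta$, Frobenius has trace $t_j$ on $H_j$ of the space of sufficiently free curves of degree $e$ with $f(\infty)=y$.

\begin{lemma}\label{series}
We have $t_0=1$ and $|t_j|\leq C_3^{j+1}q^{-j/2}$ for a constant $C_3$.
\end{lemma}

\begin{proof}
Compute $t_j$ in degree $e=\lceil(j+1)/\eta\rceil$. By Deligne's theorem, the eigenvalues of Frobenius on $H_j$ have modulus at most $q^{-j/2}$. Their number is at most $C^e$, by Lemma \ref{betti}. For $j=0$, change $\rho$ so that Lemma \ref{bounded}(3) also holds in degree $\lceil1/\eta\rceil$. As $\varepsilon$ is small, the geometric generic fibre over $X$ is then non-empty and irreducible. Hence $t_0=1$.
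\end{proof}

For large $q$ we may therefore define
$$
c_X=\frac{\#X(\Fq)}{q^n}\sum_{j\geq0}(-1)^jt_j=1+O(q^{-1/2}).
$$

\section{Error term}

Take $E=e\geq2/\eta$, and let $1\leq s=\deg Z\leq\eta e/2$. The curves counted by $N_y(e)$ are the $\Fq$-points of a smooth variety $M$ of dimension $re+n-ns$. By the Grothendieck--Lefschetz trace formula, Deligne's theorem and Lemma \ref{betti},
\begin{equation}\label{trace}
\frac{N_y(e)}{q^{re+n-ns}}=\sum_{j\leq\eta e/2}(-1)^j\operatorname{Tr}\big(\mathrm{Frob}\mid H_j(M_{\overline{\mathbb F}_q})\big)+O\big(C^eq^{-\eta e/4}\big).
\end{equation}
We saw in Section \ref{mainterm} that the sum does not depend on $y$.

Let $N(e)$ be the number of all sufficiently free curves of degree $e$ over $\Fq$. Take $Z=\{\infty\}$ in \eqref{trace} and sum over $y$. By Lemma \ref{series}, and after enlarging $C$, we obtain
$$
N(e)=q^{re+n}\big(c_X+O(C^eq^{-\eta e/4})\big).
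$$
For general $Z$, averaging \eqref{trace} over $Y_Z(\Fq)$ gives
$$
N_y(e)=\frac{N(e)}{\#Y_Z(\Fq)}+O\big(C^eq^{re+n-ns-\eta e/4}\big).
$$
If $q_0$ is large, then $\#Y_Z(\Fq)\leq2^sq^{ns}$ and $(2C)^e\leq q^{\eta e/8}$. In particular $c_X$ is the limit of $N(e)/q^{re+n}$, so it is real and positive. Theorem \ref{main} follows, with $\eta/8$ in place of $\eta$.\qed

\end{document}
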